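\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\WP}{\mathrm{WPIC}_{+}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}

\title[Expanders with half non-negative isotropic curvature]{Existence and uniqueness of expanding Ricci solitons with half non-negative isotropic curvature}
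\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the four-dimensional asymptotically conical (AC) expanding gradient Ricci solitons with half non-negative isotropic curvature whose oriented link is that of a quotient singularity $\C^{2}/\Gamma$. If the minimal resolution has no $(-2)$-curves, then every cone of non-negative Ricci curvature over $S^{3}/\Gamma$ is the tangent cone of exactly one such soliton. Otherwise there are none. No symmetry, K\"ahler or smallness assumption is made. We deduce that an AC expanding gradient Ricci soliton coming out of a K\"ahler cone of non-negative scalar curvature inherits the K\"ahler structure if and only if it has half non-negative isotropic curvature for the complex orientation. We also deduce that every non-flat K\"ahler cone metric of non-negative scalar curvature on an $A_{n}$ ($n\geq2$) or $D_{n}$ singularity is desingularised by a smooth non-K\"ahler expanding soliton.
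\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
An \emph{expanding gradient Ricci soliton} is a complete Riemannian manifold $(M,g)$ together with a function $f$ such that
\begin{equation}\label{soliton}
\Ric_{g}=\nabla^{2}f-\tfrac{1}{2}g.
\end{equation}
If it is asymptotically conical (AC), then it generates a smooth self-similar Ricci flow whose initial condition is its tangent cone at infinity. Such solitons are the proposed means of continuing a four-dimensional Ricci flow past a conical singularity; see \cite{FIK,BC}. One would therefore like to know which cones they desingularise, when they are unique, and what structure they inherit from the cone.

These questions have good answers in two classes. Cones of positive curvature are desingularised by positively curved solitons on $\R^{n}$, uniquely within that class, by work of Schulze--Simon \cite{SS} and Deruelle \cite{Der}. A K\"ahler cone is desingularised by an AC K\"ahler soliton precisely when its canonical model is smooth, again uniquely, by work of Conlon--Deruelle \cite{CD} and Conlon--Deruelle--Sun \cite{CDS}.

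Less is known outside these classes. The degree theory of Bamler--Chen \cite{BC} produces a soliton for each cone of non-negative scalar curvature over $S^{3}/\Gamma$. It lives on $\R^{4}/\Gamma$, so it is singular unless $\Gamma$ is trivial. Their compactness theorem excludes Ricci-flat ALE bubbles by means of a vanishing assumption on second homology, and so does not apply to resolutions. Smooth examples with large symmetry groups are constructed in \cite{NW,Don}, among other places. AC expanding solitons can be unstable, even in dimension four \cite{DOS}.

The starting point of this article is a recent example of Bamler--Chen--Conlon \cite{BCC}. By a theorem of Kotschwar \cite{Kot}, an AC \emph{shrinking} gradient soliton with a K\"ahler cone is K\"ahler. They show that this is false for expanding solitons. They perturb the Feldman--Ilmanen--Knopf soliton on $\mathcal{O}(-3)$, whose flat cone is K\"ahler for both orientations, and obtain smooth non-K\"ahler solitons for certain nearly flat K\"ahler cone metrics on the $A_{2}$ singularity. This raises two questions. What decides whether the K\"ahler property passes from the cone to the soliton? And do the smooth solitons persist far from the K\"ahler ones, or do they degenerate?

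We answer both questions for cones of non-negative Ricci curvature, by showing that the K\"ahler classification extends to a purely Riemannian class of solitons.

\subsection{Results}
On an oriented Riemannian four-manifold with scalar curvature $R$, let $A=W^{+}+\frac{R}{12}$ be the part of the curvature operator that maps self-dual two-forms to self-dual two-forms. Let $a_{1}\leq a_{2}\leq a_{3}$ be its eigenvalues. The metric has \emph{half non-negative isotropic curvature}, abbreviated $\WP$, if
$$a_{1}+a_{2}\geq0.$$
This condition is preserved by the Ricci flow \cite{Ham97,RS}. It depends on the orientation, and it places no restriction on $W^{-}$ or on the trace-free Ricci tensor. K\"ahler surfaces with $R\geq0$ satisfy it. A cone satisfies it if and only if it has $\Ric\geq0$, so the curvature hypothesis on the cone in our main theorem is necessary. All solitons below are smooth, have one end, and are oriented compatibly with their cones.

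\begin{mtheorem}\label{thmA}
Let $\Gamma\subset U(2)$ be a finite group acting freely on $S^{3}$, and orient $S^{3}/\Gamma$ as the link of $\C^{2}/\Gamma$. Let $C_{0}$ be any Riemannian cone over $S^{3}/\Gamma$ with non-negative Ricci curvature. Then $C_{0}$ is the tangent cone of a $\WP$ AC expanding gradient Ricci soliton if and only if the minimal resolution $M_{\Gamma}$ of $\C^{2}/\Gamma$ contains no $(-2)$-curves. In that case the soliton is unique, its underlying manifold is diffeomorphic to $M_{\Gamma}$, and every orientation-preserving isometry of the link extends to an isometry of the soliton.
\end{mtheorem}

For coprime $p>q>0$, let $\Gamma_{p,q}$ be the group generated by $\operatorname{diag}(e^{2\pi i/p},e^{2\pi iq/p})$. Call $(p,q)$ \emph{admissible} if every entry of the Hirzebruch--Jung continued fraction of $p/q$ is at least $3$. The non-trivial groups for which the soliton exists are, up to conjugacy, the $\Gamma_{p,q}$ with $(p,q)$ admissible; cf.~\cite[Corollary C]{CDS}. The second Betti number of $M_{\Gamma}$ is the length of the continued fraction and can be arbitrarily large. Both orientations of a lens space arise from quotient singularities. Theorem \ref{thmA} therefore lists all $\WP$ AC expanding gradient solitons whose link has cyclic fundamental group.

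Cao--Xie \cite{CX} showed that an expanding gradient soliton with half non-negative isotropic curvature is locally reducible, is locally K\"ahler, or satisfies the strict inequality. They classified the last case when the cone is rotationally symmetric and the Ricci tensor has a triple eigenvalue.

The next result is a forward-in-time counterpart of Kotschwar's theorem. Non-negative scalar curvature is the natural hypothesis for cones that arise at finite-time singularities.

\begin{mtheorem}\label{thmB}
Let $(M^{4},g,f)$ be an AC expanding gradient Ricci soliton whose tangent cone is a K\"ahler cone $(C_{0},J_{0})$ of non-negative scalar curvature, with its complex orientation. The following are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $g$ is K\"ahler with respect to a complex structure that extends $J_{0}$.
\item $g$ is $\WP$.
\item $a_{1}+a_{2}>-\frac{1}{3}$ everywhere, in the normalisation \eqref{soliton}.
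\end{enumerate}
\end{mtheorem}

With the opposite orientation we find that the phenomenon discovered in \cite{BCC} is not confined to nearly flat cones, nor to cyclic groups.

\begin{mcor}\label{corC}
Let $C_{0}$ be a non-flat K\"ahler cone of non-negative scalar curvature. Suppose that it is biholomorphic to an $A_{n}$ singularity with $n\geq2$, to a $D_{n}$ singularity with $n\geq4$, or to $\C^{2}/\Gamma_{p,p-q}$ with $(p,q)$ admissible. Then $C_{0}$ is the tangent cone of a smooth AC expanding gradient Ricci soliton, and no such soliton is K\"ahler for any complex structure.
\end{mcor}

These results rest on a stability theorem. Write $\Delta_{f}=\Delta+\nabla_{\nabla f}$ and $d\mu=e^{f}d\!\operatorname{vol}_{g}$, and let $L=\Delta_{f}+2\Rm$ be the weighted Lichnerowicz operator.

\begin{mtheorem}\label{thmD}
Every $\WP$ AC expanding gradient Ricci soliton is strictly stable. That is, there exists $c>0$ such that $-\int\ip{Lh}{h}\,d\mu\geq c\int|h|^{2}\,d\mu$ for all compactly supported symmetric two-tensors $h$.
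\end{mtheorem}

Stability was known for K\"ahler solitons, by Naff--Ozuch \cite{NO} and Lavoyer--Thompson \cite{LT}, and under conditions that imply $\Ric\geq0$ \cite{Der,CLL}. When $\Gamma$ is non-trivial, the solitons of Theorem \ref{thmA} never have $\Ric\geq0$, because $M_{\Gamma}$ carries no proper strictly convex function.

Theorem \ref{thmA} is proved by a continuity method in which the cone is deformed to the flat one by the Ricci flow of its link. There are three main points.

The first is Theorem \ref{thmD}. We lift $h$ to a $\Lambda^{+}$-valued two-form, distributing the trace of $h$ in proportion to the tensor $A+\frac{1}{4}$. With this choice the trace-free Ricci tensor, over which we have no control, enters the second variation only through a perfect square. Stability of Einstein metrics under a condition on $A$ alone appears in work of Fine--Krasnov--Singer \cite{FKS}; there the trace of $h$ decouples.

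The second is compactness. Any bubble is covered by a hyper-K\"ahler ALE space, and so forces the soliton to contain an immersed minimal sphere with normal Euler number $-2$. This violates an adjunction inequality, which is a soliton analogue of one of Fine--Panov \cite{FP}. The argument takes the place of the topological hypothesis in \cite{BC}. It is related to the obstructions to desingularisation found by Biquard \cite{Biq} and Deruelle--Ozuch \cite{DO}, and a similar persistence of minimal spheres is used in \cite{BR}.

The third is that a $\WP$ soliton with flat cone $\C^{2}/\Gamma$ must be K\"ahler, so that \cite{CDS} applies at the end of the path.

Two limitations should be noted. Uniqueness and non-existence are asserted only for $\WP$ solitons, or equivalently (Lemma \ref{gap}) for those with $a_{1}+a_{2}>-\frac13$. Also, for non-cyclic $\Gamma$ with the non-complex orientation, we show that the number of $\WP$ solitons is finite and independent of the cone, but we do not compute it.

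\section{Preliminaries}

\subsection{Curvature in dimension four}\label{algebra}
Given an oriented orthonormal frame $e_{1},\ldots,e_{4}$, we take the forms $e^{ij}=e^{i}\wedge e^{j}$, $i<j$, to be orthonormal. For $\Lambda^{\pm}$ we use the orthonormal bases
$$\omega_{1}^{\pm}=\tfrac{1}{\sqrt2}(e^{12}\pm e^{34}),\qquad\omega_{2}^{\pm}=\tfrac{1}{\sqrt2}(e^{13}\pm e^{42}),\qquad\omega_{3}^{\pm}=\tfrac{1}{\sqrt2}(e^{14}\pm e^{23}).$$
The curvature operator, normalised to be the identity on the unit sphere, is
$$\mathcal{R}=\begin{pmatrix}A&B\\B^{t}&A_{-}\end{pmatrix},\qquad\rho:=\tr A=\tr A_{-}=\frac{R}{4}.$$
The least eigenvalue of $\rho-A$ is $a_{1}+a_{2}$, so $\WP$ means that $\rho-A\geq0$. Taking the trace shows that it implies $R\geq0$. On a K\"ahler surface the eigenvalues of $A$ are $0,0,\frac R4$. We use the Hilbert--Schmidt inner product on matrices, and $P^{\#}$ denotes the cofactor matrix of $P$ in the above bases.

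A symmetric two-tensor $h$ acts on two-forms by $\hat{h}(\alpha)=\alpha(h\,\cdot,\cdot)+\alpha(\cdot,h\,\cdot)$, and
$$\hat{h}=\begin{pmatrix}\varphi&H\\H^{t}&\varphi\end{pmatrix},\qquad\varphi=\tfrac12\tr h,\qquad H:\Lambda^{-}\to\Lambda^{+}.$$
If $h=\operatorname{diag}(\lambda_{1},\ldots,\lambda_{4})$, then $H$ is diagonal with entries $H_{a}=\lambda_{1}+\lambda_{a+1}-\varphi$. It follows that $h\mapsto(\varphi,H)$ is a parallel isometry. It sends $\Ric$ to $(2\rho,2B)$.

In the same frame, $2\ip{\Rm(h)}{h}=4\sum_{i<j}K_{ij}\lambda_{i}\lambda_{j}$, where the $K_{ij}$ are sectional curvatures. Here $K_{12}$ and $K_{34}$ equal $\frac12(A+A_{-})_{11}+B_{11}$ and $\frac12(A+A_{-})_{11}-B_{11}$ respectively, and
$$4\lambda_{1}\lambda_{2}=(\varphi+H_{1})^{2}-(H_{2}+H_{3})^{2},\qquad4\lambda_{3}\lambda_{4}=(\varphi-H_{1})^{2}-(H_{2}-H_{3})^{2}.$$
Summing over cyclic permutations of the three indices of $H$ gives
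\begin{equation}\label{rmh}
2\ip{\Rm(h)}{h}=2\rho\varphi^{2}-2\ip{(\rho-A)H}{H}+2\ip{HA_{-}}{H}+4\varphi\ip{B}{H}-4\ip{B}{H^{\#}}.
\end{equation}

\subsection{Riemannian cones}\label{cones}
Let $S$ be a closed connected oriented three-manifold with a metric $\gamma$. The \emph{cone} with \emph{link} $(S,\gamma)$ is $C_{0}=(0,\infty)\times S$ with the metric $g_{\gamma}=dr^{2}+r^{2}\gamma$ and the product orientation. Its Ricci tensor is $\Ric_{\gamma}-2\gamma$.

Take $e_{1}=\partial_{r}$ and let $e_{2},e_{3},e_{4}$ diagonalise the Ricci tensor. Then $A=\frac12\operatorname{diag}(K_{34},K_{24},K_{23})$, and so $\rho-A=\frac12\operatorname{diag}(\Ric_{22},\Ric_{33},\Ric_{44})$. Hence
$$g_{\gamma}\text{ is }\WP\iff\Ric_{g_{\gamma}}\geq0\iff\Ric_{\gamma}\geq2\gamma.$$
On a K\"ahler cone the Ricci tensor has eigenvalues $0,0,\frac R2,\frac R2$, so these conditions then amount to $R\geq0$.

\subsection{Asymptotically conical expanding Ricci solitons}

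\begin{definition}\label{AC}
An \emph{expander over $\gamma$} is a connected oriented expanding gradient Ricci soliton $(M,g,f)$ together with an orientation-preserving diffeomorphism $\Phi$ from an end $\{r>r_{0}\}$ of $C_{0}$ onto the complement of a compact subset of $M$, such that $d\Phi(r\partial_{r})=2\nabla f$ and
\begin{equation}\label{asymp}
|(\nabla^{g_{\gamma}})^{m}(\Phi^{*}g-g_{\gamma})|_{g_{\gamma}}\leq C_{m}r^{-2-m}\qquad\text{for all }m\geq0.
\end{equation}
Two expanders over $\gamma$ are identified if there is an isometry $\Psi$ between them with $\Psi\circ\Phi=\Phi'$ for large $r$. We write $\MM(\gamma)$ for the set of $\WP$ expanders over $\gamma$. The manifold $M$ is not prescribed.
\end{definition}

Every AC expanding gradient soliton admits such a map $\Phi$ \cite[Theorem 3.8]{CDS}. We normalise $f$ so that the standard identities read
\begin{equation}\label{ids}
\Delta f=R+2,\qquad R+|\nabla f|^{2}=f,\qquad\Delta_{f}f=f+2,\qquad\Delta_{f}R+R+2|\Ric|^{2}=0.
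\end{equation}
Hamilton's evolution equation for $A$ \cite{Ham86} and the soliton equation give, respectively,
\begin{gather}
\Delta_{f}A+A+2A^{2}+4A^{\#}+2BB^{t}=0,\label{eqA}\\
\widehat{\nabla^{2}f}=\begin{pmatrix}2\rho+1&2B\\2B^{t}&2\rho+1\end{pmatrix}.\label{hess}
\end{gather}

The flow of $\nabla f$ extends $\Phi$ to an open embedding of all of $C_{0}$, still with $d\Phi(r\partial_{r})=2\nabla f$. The associated Ricci flow $g(t)$, $t>0$, satisfies $\Phi^{*}g(t)=t\,\nu_{t}^{*}\Phi^{*}g$, where $\nu_{t}(r,x)=(r/\sqrt t,x)$. Thus $\Phi^{*}g(t)\to g_{\gamma}$ locally smoothly as $t\to0$. The following is standard.

\begin{lemma}\label{uniform}
Let $\gamma_{j}\to\gamma$ smoothly. Then all expanders over the $\gamma_{j}$ satisfy \eqref{asymp} on $\{r\geq r_{0}\}$, with the same $r_{0}$ and the same constants $C_{m}$.
\end{lemma}

\begin{proof}
Each flow $g_{j}(t)$ is complete, with bounded curvature on $[t_{0},\infty)$ for every $t_{0}>0$. As $t_{0}\to0$, $\Phi_{j}^{*}g_{j}(t_{0})$ tends to $g_{\gamma_{j}}$ on $\{\frac14\leq r\leq4\}$. Pseudolocality \cite[Theorem 10.3]{Per}, \cite{CTY,Lu} therefore bounds the curvature on $\{\frac12\leq r\leq2\}\times(0,T]$, with $T$ and the bound independent of $j$. By Shi's local estimates with initial derivative bounds, we get $|(\nabla^{g_{\gamma_j}})^{m}(\Phi_{j}^{*}g_{j}(t)-g_{\gamma_{j}})|\leq C_{m}t$ on $\{r=1\}$ for $t\leq T$. By self-similarity, this is \eqref{asymp} for $r\geq T^{-1/2}$.
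\end{proof}

\subsection{Deformations of expanders}
Expanders $p_{j}$ over $\gamma_{j}$ \emph{converge} to an expander $p$ over $\gamma$ if $\gamma_{j}\to\gamma$ smoothly and if, for large $j$, they can be represented on the manifold of $p$, with the same map $\Phi$ on a fixed end, so that $(g_{j},f_{j})\to(g,f)$ locally smoothly. By Lemma \ref{uniform}, the curvature tensors then converge uniformly. Limits are unique, by the Arzel\`a--Ascoli theorem. Let $H^{1}_{f}$ denote the Sobolev space defined by $d\mu$.

\begin{theorem}[Bamler--Chen \cite{BC}]\label{deform}
Let $\gamma_{s}$ be a smooth family of metrics on $S$. Let $p_{0}$ be an expander over $\gamma_{0}$ for which $L$ has trivial kernel in $H^{1}_{f}$. Then the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For small $|s|$ there is an expander $p_{s}$ over $\gamma_{s}$, and $p_{s}\to p_{0}$ as $s\to0$.
\item If $s_{j}\to0$ and expanders $q_{j}$ over $\gamma_{s_{j}}$ converge to $p_{0}$, then $q_{j}=p_{s_{j}}$ for large $j$.
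\end{enumerate}
\end{theorem}

This is the non-degenerate case of their local theory, which makes no assumption on topology or on the sign of the curvature. The kernel of $L$ on their weighted H\"older spaces lies in $H^{1}_{f}$ \cite[Proposition 5.38]{BC}. When it vanishes, the map sending a soliton in the moduli space of \cite[Section 3]{BC} to its cone is a local diffeomorphism \cite[Proposition 8.34]{BC}. The solitons over $\gamma_{s}$ are smooth and gradient by \cite[Lemma 3.15 and Proposition 6.1]{BC}. Convergence in \cite{BC} involves finitely many derivatives; Shi's estimates improve it to smooth convergence of suitable representatives. See also \cite[Claim 3.1]{BCC}, where the existence statement is used in the same way.

\subsection{K\"ahler expanders}
If $g_{\gamma}$ is K\"ahler with respect to $J_{0}$, we call an expander over $\gamma$ \emph{$J_{0}$-K\"ahler} if $g$ is K\"ahler for a complex structure $J$ with $\Phi^{*}J=J_{0}$.

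\begin{theorem}[{\cite[Theorem A]{CD}, \cite[Theorem A and Corollary B]{CDS}}]\label{kahler}
A $J_{0}$-K\"ahler expander over $\gamma$ exists if and only if $(C_{0},J_{0})$ has a smooth canonical model. It is then unique, $M$ is the canonical model, and $\Phi^{-1}$ extends to the resolution map.
\end{theorem}

For $\C^{2}/\Gamma$, the canonical model is smooth exactly when $M_{\Gamma}$ has no $(-2)$-curves, and it is then $M_{\Gamma}$.

If $g$ is K\"ahler for any $J$, then $\nabla^{2}f$ is $J$-invariant by \eqref{soliton}, so $\nabla f$ is real holomorphic. Hence $\Phi^{*}J$ is invariant under the dilations of $C_{0}$. It is parallel for every $\Phi^{*}g(t)$, and therefore for $g_{\gamma}$.

\subsection{Three maximum principles}
The first lemma should be compared with \cite[Theorem 1.6]{Chan}. We give a short proof that includes scalar-flat cones.

\begin{lemma}\label{scalar}
An expander whose cone has non-negative scalar curvature has $R\geq0$.
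\end{lemma}

\begin{proof}
Put $y=-R$ and $z=|\nabla f|^{2}$, so that $f=z-y$. By \eqref{asymp}, $\limsup yz\leq0$ at infinity. Suppose that $yz$ has a positive maximum. At that point $y,z>0$, and with $s=y+z$ we have $\nabla y=-\frac ys\nabla f$ and $\nabla z=\frac zs\nabla f$. By \eqref{ids}, $\Delta_{f}y\geq-y+\frac12y^{2}$ and $\Delta_{f}z=\Delta_{f}y+z-y+2$. Hence
$$0\geq\Delta_{f}(yz)=s\,\Delta_{f}y+y(z-y+2)-\frac{2yz^{2}}{s^{2}}\geq y^{2}\left(\frac{(s-2)^{2}}{2s}+\frac{2z}{s^{2}}\right)>0,$$
a contradiction. So $\nabla f=0$ on the open set $\{R<0\}$, and there $R=\Delta f-2=-2$. This set is thus also closed. It is not all of $M$, so it is empty.
\end{proof}

\begin{lemma}\label{gap}
An expander with $a_{1}+a_{2}>-\frac13$ whose cone has $\Ric\geq0$ is $\WP$.
\end{lemma}

\begin{proof}
Put $v=-(a_{1}+a_{2})$, the largest eigenvalue of $A-\rho$. Subtracting from \eqref{eqA} its trace gives
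$$\Delta_{f}(A-\rho)+(A-\rho)=2(\rho^{2}-A^{2}-2A^{\#})+2(|B|^{2}-BB^{t}).$$
The last term is non-negative. On a unit eigenvector $\omega$ with eigenvalue $a_{3}=\rho+v$, the first bracket on the right equals $-2\rho v-v^{2}-2a_{1}a_{2}\geq-2\rho v-\frac32v^{2}$. Set $V=1+R+3\max(v,0)$. At points where $v>0$ we obtain
\begin{equation}\label{sub}
\ip{(\Delta_{f}(A-\rho))\omega}{\omega}+Vv\geq0.
\end{equation}

By Lemma \ref{scalar}, $f\geq0$. By \eqref{ids},
$$(\Delta_{f}+V)e^{-f}=(3\max(v,0)-1)e^{-f}<0,$$
and $(\Delta_{f}+V)(f+1)^{-3/2}=(-\frac12+o(1))(f+1)^{-3/2}$ at infinity. So for small $\varepsilon>0$, the function $w=e^{-f}+\varepsilon(f+1)^{-3/2}$ satisfies $(\Delta_{f}+V)w<0$ on $M$.

Section \ref{cones} and \eqref{asymp} give $v\leq Cr^{-4}$ on the end, whereas $w\geq cr^{-3}$ there. If $v$ is positive somewhere, then $v/w$ therefore has a positive maximum $m$ at some point $x$. Extend $\omega$ from $x$ by radial parallel transport. Then $\ip{(A-\rho)\omega}{\omega}\leq mw$, with equality at $x$. The left side of \eqref{sub} at $x$ is thus at most $m(\Delta_{f}+V)w<0$, a contradiction.
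\end{proof}

\begin{lemma}\label{lowest}
A $\WP$ expander has $a_{1}\geq-\frac16$.
\end{lemma}

\begin{proof}
The curvature decays, so if $a_{1}$ is negative somewhere then it has a negative minimum. There $a_{3}\geq a_{2}\geq-a_{1}>0$, and \eqref{eqA} gives $0\geq a_{1}+2a_{1}^{2}+4a_{2}a_{3}\geq a_{1}+6a_{1}^{2}$.
\end{proof}

\section{Proof of Theorem \ref{thmD}}

Define
$$T=A+\tfrac14,\qquad\tau=\tr T=\frac{R+3}{4},\qquad D=\tau-T=\rho-A+\tfrac12,$$
and let $\sigma_{2},\sigma_{3}$ be the second and third elementary symmetric functions of the eigenvalues of $T$. We regard a $\Lambda^{+}$-valued two-form as a map $\Theta=(P\ \,H):\Lambda^{+}\oplus\Lambda^{-}\to\Lambda^{+}$. Let $d$ be the exterior covariant derivative, and let $\delta_{f}=\delta-\iota_{\nabla f}$ be its adjoint with respect to $d\mu$.

\begin{prop}\label{identity}
Let $(M^{4},g,f)$ be an oriented expanding gradient Ricci soliton with $\tau>0$. Let $h=(\varphi,H)$ be a compactly supported symmetric two-tensor. Set $u=\varphi/\tau$ and $\Theta=(uT\ \,H)$. Then
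$$-\int\ip{Lh}{h}\,d\mu=\int\Big(|d\Theta|^{2}+|\delta_{f}\Theta|^{2}+2\sigma_{2}|\nabla u|^{2}+\frac{\tau}{4}u^{2}+2\ip{D(H-uB)}{H-uB}\Big)d\mu.$$
\end{prop}

We begin with a weighted form of the Weitzenb\"ock formula familiar from Yang--Mills theory \cite{BL}.

\begin{claim}\label{weitz}
For every compactly supported $\Theta=(P\ \,H)$,
\begin{align*}
\int\big(|d\Theta|^{2}+|\delta_{f}\Theta|^{2}\big)d\mu=\int\Big(&|\nabla\Theta|^{2}-|\Theta|^{2}-2\ip{PA}{P}-2\ip{HA_{-}}{H}\\
&-4\ip{PB}{H}-4\ip{A}{P^{\#}}+4\ip{B}{H^{\#}}\Big)d\mu.
\end{align*}
\end{claim}

\begin{proof}[Proof of Claim \ref{weitz}]
Let $X_{\alpha}$ run through the basis $\omega_{a}^{\pm}$ of $\Lambda^{2}\cong\mathfrak{so}(4)$. Write $X_{\alpha}'$ for its action on the two-form part of $\Theta$, and $X''_{\alpha}$ for its action on the values. The usual Weitzenb\"ock formula reads $d\delta+\delta d=\nabla^{*}\nabla+Q$, where
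$$\ip{Q\Theta}{\Theta}=\sum_{\alpha,\beta}\mathcal{R}_{\alpha\beta}\ip{X'_{\alpha}\Theta}{X'_{\beta}\Theta+X''_{\beta}\Theta}.$$
Let $E_{a}$ be the matrix of the cross product with the $a$-th basis vector of $\R^{3}$. Up to a common sign, $\omega_{a}^{\pm}$ acts by $\pm\sqrt2E_{a}$ on $\Lambda^{\pm}$ and by zero on $\Lambda^{\mp}$. Hence
$$(\omega_{a}^{+})'\Theta=-\sqrt2\,(PE_{a}\ \,0),\qquad(\omega_{a}^{-})'\Theta=\sqrt2\,(0\ \,HE_{a}),\qquad(\omega_{a}^{+})''\Theta=\sqrt2\,(E_{a}P\ \,E_{a}H),$$
and $(\omega_{a}^{-})''\Theta=0$. We have $\sum A_{ab}E_{a}E_{b}^{t}=\rho-A$, and likewise for $A_{-}$. We also have $\ip{NE_{a}}{E_{b}N}=2(N^{\#})_{ba}$ for every matrix $N$. By equivariance, both identities need only be checked on diagonal matrices. Therefore
$$\ip{Q\Theta}{\Theta}=2\ip{P(\rho-A)}{P}+2\ip{H(\rho-A_{-})}{H}-4\ip{A}{P^{\#}}+4\ip{B}{H^{\#}}.$$
By Cartan's formula,
$$(d\delta_{f}+\delta_{f}d)\Theta=(d\delta+\delta d)\Theta-\nabla_{\nabla f}\Theta-\Theta\circ\widehat{\nabla^{2}f}=-\Delta_{f}\Theta+Q\Theta-\Theta\circ\widehat{\nabla^{2}f}.$$
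By \eqref{hess}, $\ip{\Theta\circ\widehat{\nabla^{2}f}}{\Theta}=(2\rho+1)|\Theta|^{2}+4\ip{PB}{H}$. Pairing with $\Theta$ and integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Let $I$ be $-\int\ip{Lh}{h}\,d\mu$ minus $\int(|d\Theta|^{2}+|\delta_{f}\Theta|^{2})\,d\mu$. We compare \eqref{rmh} with Claim \ref{weitz}, taking $P=uT$ and $\varphi=u\tau$. The terms containing $\nabla H$, $A_{-}$ and $H^{\#}$ cancel, leaving
\begin{equation}\label{I}
I=\int\Big(|\nabla(u\tau)|^{2}-|\nabla(uT)|^{2}+Zu^{2}-4u\ip{DB}{H}+2\ip{DH}{H}\Big)d\mu,
\end{equation}
where $Z=|T|^{2}-2\rho\tau^{2}+2\ip{TA}{T}+4\ip{A}{T^{\#}}$. Substitute $A=T-\frac14$ and $\rho=\tau-\frac34$, and use
$$|T|^{2}=\tau^{2}-2\sigma_{2},\qquad\tr T^{3}=\tau^{3}-3\tau\sigma_{2}+3\sigma_{3},\qquad\tr T^{\#}=\sigma_{2},\qquad\ip{T}{T^{\#}}=3\sigma_{3}.$$
This gives
$$Z=|T|^{2}+\tau^{2}-6\tau\sigma_{2}+18\sigma_{3}.$$

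Since $\tau\Delta_{f}\tau-\ip{T}{\Delta_{f}T}=\ip{D}{\Delta_{f}T}$, integration by parts yields
\begin{equation}\label{parts}
\int\big(|\nabla(u\tau)|^{2}-|\nabla(uT)|^{2}\big)d\mu=\int\big(2\sigma_{2}|\nabla u|^{2}-u^{2}\ip{D}{\Delta_{f}T}\big)d\mu.
\end{equation}
Next, $A+2A^{2}=2T^{2}-\frac18$ and $4A^{\#}=4T^{\#}-D+\frac14$. So \eqref{eqA} becomes
$$-\Delta_{f}T=2T^{2}+4T^{\#}-D+\tfrac18+2BB^{t}.$$
We have $\ip{D}{T^{2}}=\ip{D}{T^{\#}}=\tau\sigma_{2}-3\sigma_{3}$, as well as $|D|^{2}=\tau^{2}+|T|^{2}$ and $\tr D=2\tau$. Hence
$$-\ip{D}{\Delta_{f}T}=-Z+\frac\tau4+2\ip{DB}{B}.$$
Insert this into \eqref{parts}, and then \eqref{parts} into \eqref{I}. The terms in $Z$ cancel, and the terms containing $D$ combine to $2\ip{D(H-uB)}{H-uB}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
On a $\WP$ expander, $D\geq\frac12$ and $\tau\geq\frac34$. By Lemma \ref{lowest}, $T\geq\frac1{12}$, so $\sigma_{2}>0$. Proposition \ref{identity} gives
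$$-\int\ip{Lh}{h}\,d\mu\geq\int\Big(\tfrac3{16}u^{2}+|H-uB|^{2}\Big)d\mu.$$
As $\tau$ and $B$ are bounded and $|h|^{2}=\tau^{2}u^{2}+|H|^{2}$, the right side is at least $c\int|h|^{2}\,d\mu$.
\end{proof}

The form $\int(|\nabla h|^{2}-2\ip{\Rm(h)}{h})\,d\mu$ is continuous on $H^{1}_{f}$, and compactly supported tensors are dense in that space. So $L$ has trivial kernel in $H^{1}_{f}$, and Theorem \ref{deform} applies at every $\WP$ expander.

\section{Proof of Theorem \ref{thmA}}

\subsection{Minimal surfaces}

\begin{lemma}\label{adj}
Let $\Sigma$ be a closed oriented immersed minimal surface in a $\WP$ expander, and let $e(\Sigma)$ be the Euler number of its normal bundle. Then
$$\chi(\Sigma)+e(\Sigma)\leq-\frac{\operatorname{Area}(\Sigma)}{4\pi}<0.$$
\end{lemma}

\begin{proof}
Take an oriented frame in which $e_{1},e_{2}$ is an oriented frame of $\Sigma$. The shape operators of $e_{3}$ and $e_{4}$ have the form $\left(\begin{smallmatrix}x_{1}&x_{2}\\x_{2}&-x_{1}\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}x_{3}&x_{4}\\x_{4}&-x_{3}\end{smallmatrix}\right)$. By the Gauss and Ricci equations, the curvatures of the tangent and normal bundles satisfy
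$$K_{\Sigma}+K_{N}=\ip{\mathcal{R}e^{12}}{e^{12}+e^{34}}-\sum_{i}x_{i}^{2}\pm2(x_{1}x_{4}-x_{2}x_{3})\leq A_{11}+B_{11}.$$
Minimality and \eqref{hess} give
$$\Delta_{\Sigma}f=\ip{\widehat{\nabla^{2}f}\,e^{12}}{e^{12}}=2\rho+1+2B_{11}.$$
Since $A_{11}\leq\rho$, it follows that $K_{\Sigma}+K_{N}\leq\frac12\Delta_{\Sigma}f-\frac12$. Now integrate over $\Sigma$.
\end{proof}

\subsection{Compactness}

\begin{prop}\label{compact}
If $\gamma_{j}\to\gamma$ smoothly and $p_{j}\in\MM(\gamma_{j})$, then a subsequence of the $p_{j}$ converges to an element of $\MM(\gamma)$.
\end{prop}

Write $p_{j}=(M_{j},g_{j},f_{j},\Phi_{j})$. Take $r_{0}$ as in Lemma \ref{uniform}, so large that $\frac12g_{\gamma_{j}}\leq\Phi_{j}^{*}g_{j}\leq2g_{\gamma_{j}}$ on $\{r\geq r_{0}\}$. Let $K_{j}=M_{j}\setminus\Phi_{j}(\{r>r_{0}\})$. This is a compact domain with boundary $\Phi_{j}(\{r=r_{0}\})$. All constants below are independent of $j$, and we often drop the index.

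\begin{claim}\label{core}
On $K_{j}$, the functions $f$, $R$ and $|\nabla f|$ are uniformly bounded. The sets $K_{j}$ have uniformly bounded diameter in $M_{j}$. There exists $\kappa>0$ such that $\operatorname{vol}B(x,s)\geq\kappa s^{4}$ for all $x\in K_{j}$ and $s\leq1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{core}]
On $\partial K_{j}$, $f=R+|\nabla f|^{2}$ is bounded by Lemma \ref{uniform}. As $\Delta f=R+2>0$, we have $f\leq C$ on $K_{j}$. Since $R\geq0$, this gives $f\geq0$ and bounds both $R$ and $|\nabla f|$.

Let $x\in K_{j}$, let $\ell$ be its distance to $\partial K_{j}$, and let $d_{x}$ be the distance function from $x$. Consider a minimising unit-speed geodesic from $x$ to a point of $B(x,\ell)$. Let $\eta$ be the function on it that increases linearly from $0$ to $1$ on the final segment of length $\min(d_{x},1)$ and vanishes elsewhere. The second variation formula and \eqref{soliton} give, in the barrier sense,
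$$\Delta_{f}d_{x}\leq\int\big(3\dot\eta^{2}-\eta^{2}(\ddot f-\tfrac12)\big)+\dot f(d_{x})=\int\big(3\dot\eta^{2}+\tfrac12\eta^{2}+2\eta\dot\eta\dot f\big)\leq\frac{3}{\min(d_{x},1)}+C.$$
Hence $\psi=\sqrt{1+d_{x}^{2}}$ satisfies $\Delta_{f}\psi\leq C'$ on $B(x,\ell)$. Since $\Delta_{f}f\geq2$, the function $C'f-\psi$ has no local maximum in this ball. Comparing its values at $x$ and on the boundary gives $-1\leq C'C-\ell$. So $\ell$ is bounded. As $\partial K_{j}$ has bounded diameter, so does $K_{j}$.

A ball of fixed radius about $x$ thus contains $\Phi_{j}(\{r_{0}\leq r\leq2r_{0}\})$, whose volume is bounded below. On this ball $f$ and $|\nabla f|$ are bounded, and the Bakry--\'Emery tensor of $d\mu$ is $-\frac12g$. The volume bound now follows from the comparison theorem of Wei--Wylie \cite[Theorem 1.2(a)]{WW}.
\end{proof}

\begin{claim}\label{nobubble}
The curvatures of the $g_{j}$ are uniformly bounded.
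\end{claim}

\begin{proof}[Proof of Claim \ref{nobubble}]
Suppose that $Q_{j}=\max|\Rm_{g_{j}}|\to\infty$ along a subsequence. For large $j$ the maximum is attained at a point $x_{j}\in K_{j}$. Shi's estimates for the flows $g_{j}(t)$, $\frac12\leq t\leq1$, bound all derivatives of the curvature of $Q_{j}g_{j}$. By Claim \ref{core}, a subsequence of $(M_{j},Q_{j}g_{j},x_{j})$ converges smoothly to a complete, oriented, non-flat manifold $(N,g_{\infty})$ with Euclidean volume growth.

In the rescaled metrics, $R$ and $|\nabla f|$ tend to zero on bounded sets. So $g_{\infty}$ is scalar-flat, and the rescaled form of the last identity in \eqref{ids} shows that it is Ricci-flat. On $N$ the endomorphism $\rho-A$ is non-negative and has trace $2\rho=0$, so $A=0$. Since also $B=0$, the bundle $\Lambda^{+}N$ is flat.

The group $\pi_{1}(N)$ is finite \cite{And}. The universal cover $\widetilde N$ is therefore a non-flat hyper-K\"ahler four-manifold with Euclidean volume growth, and its complex structures induce the given orientation. It is ALE by \cite{CN,BKN}, so it is one of the spaces classified by Kronheimer \cite{Kr1,Kr2}. Each of these contains a smooth rational curve $\Sigma$ of self-intersection $-2$ that is holomorphic for one of the parallel complex structures. Indeed, take a homology class of square $-2$ and choose the complex structure so that the holomorphic symplectic form has zero period on it. Up to sign, the class is then represented by a sum of such curves; see also \cite{BR}.

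The Jacobi fields of a compact complex curve in a K\"ahler manifold are the holomorphic sections of its normal bundle \cite{Sim}. Here that bundle is $\mathcal{O}(-2)$, so the Jacobi operator of the minimal immersion $\Sigma\to N$ is invertible. By the implicit function theorem, the immersion can be perturbed to be minimal for any metric that is sufficiently close to $g_{\infty}$ near its image. So for large $j$, $(M_{j},g_{j})$ contains an immersed minimal sphere with $\chi+e=2-2=0$. This contradicts Lemma \ref{adj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Choose base points in $\partial K_{j}$. By the two claims, Shi's estimates and \eqref{soliton}, a subsequence of $(M_{j},g_{j},f_{j})$ converges in the smooth pointed sense to a complete $\WP$ soliton $(M,g,f)$. Let $\Psi_{j}$ be the comparison maps. By Lemma \ref{uniform}, the maps $\Psi_{j}^{-1}\circ\Phi_{j}$ subconverge locally smoothly on $\{r>r_{0}\}$ to an embedding $\Phi$ that satisfies \eqref{asymp} and $d\Phi(r\partial_{r})=2\nabla f$. The complement of its image is compact, by the diameter bound.

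The maps $\Psi_{j}$ and $\Phi_{j}\circ\Phi^{-1}$ become arbitrarily close on $\Phi(\{2r_{0}\leq r\leq3r_{0}\})$. Interpolating between them there, we obtain diffeomorphisms $M\to M_{j}$ that equal $\Phi_{j}\circ\Phi^{-1}$ for $r\geq3r_{0}$. These exhibit the required convergence.
\end{proof}

\subsection{Deforming the cone}
The next result holds for either orientation of the link.

\begin{prop}\label{count}
Let $S$ be a closed connected oriented three-manifold, and let $\gamma,\gamma'$ be metrics on $S$ whose cones have $\Ric\geq0$. Then $\MM(\gamma)$ is finite, and there is a bijection $\MM(\gamma)\to\MM(\gamma')$ that preserves the oriented diffeomorphism type of the underlying manifold.
\end{prop}

\begin{proof}
Let $\gamma_{s}$ be a smooth family of metrics with $\Ric_{\gamma_{s}}\geq2\gamma_{s}$. By Proposition \ref{compact}, an infinite sequence of distinct elements of $\MM(\gamma_{0})$ would subconverge in $\MM(\gamma_{0})$. This is impossible by Theorems \ref{thmD} and \ref{deform}(b). So $\MM(\gamma_{0})=\{p^{1},\ldots,p^{n}\}$ for some $n\geq0$.

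Let $p^{i}_{s}$ be the deformations given by Theorem \ref{deform}(a). For small $|s|$ they are distinct, since limits are unique. They satisfy $a_{1}+a_{2}>-\frac13$, since their curvatures converge uniformly as $s\to0$. By Lemma \ref{gap}, they lie in $\MM(\gamma_{s})$. Proposition \ref{compact} and Theorem \ref{deform}(b) show that $\MM(\gamma_{s})$ has no other elements for small $|s|$. We thus have the required bijection between nearby members of the family. By compactness of the interval, we have it between the endpoints of any piecewise smooth path in the set $\{\Ric_{\gamma}\geq2\gamma\}$.

Every $\gamma$ in this set is joined by such a path to a metric of constant curvature one. Indeed, the normalised Ricci flow starting at $\gamma$ has positive Ricci curvature and converges smoothly to a round metric \cite{Ham82}. Follow the flow for a long time, and then follow the straight segment to the limit. This path has positive Ricci curvature, so a small constant multiple of it lies in $\{\Ric_{\gamma}\geq2\gamma\}$. Its ends are joined within this set, by scaling, to $\gamma$ and to a metric of curvature one.

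Finally, any two metrics of curvature one on $S$ are isometric \cite{dR}. The isometry can be taken to preserve orientation, because every diffeomorphism of a round three-manifold is isotopic to an isometry \cite{McC}. Composing $\Phi$ with it identifies the corresponding sets $\MM$.
\end{proof}

\subsection{The flat cone}

\begin{prop}\label{flat}
Let $C_{0}$ be the flat cone $\C^{2}/\Gamma$, with its standard complex structure $J_{0}$ and orientation. Every $\WP$ expander with this cone is $J_{0}$-K\"ahler.
\end{prop}

\begin{proof}
We identify the end of $M$ with that of $C_{0}$. By \eqref{asymp}, $\Ric_{g}=O(r^{-4})$ with derivatives. In Euclidean coordinates, \eqref{soliton} reads $r\partial_{r}g_{ij}=4\Ric_{ij}$. Hence $g_{ij}-\delta_{ij}=O(r^{-4})$ with derivatives.

The flat K\"ahler form $\omega_{0}$ is exact on $C_{0}$. Cutting off a primitive gives a closed two-form $\alpha$ on $M$ that equals $\omega_{0}$ for large $r$. Its self-dual and anti-self-dual parts with respect to $g$ satisfy $\alpha^{-}=O(r^{-4})$ and $\nabla\alpha^{\pm}=O(r^{-5})$.

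We first show that $d\alpha^{+}$ lies in the $L^{2}$-closure $\mathcal V$ of $\{d\eta:\eta\in C_{c}^{\infty}(\Lambda^{+})\}$. Write its component orthogonal to $\mathcal V$ as $*\xi$, where $\xi$ is an $L^{2}$ one-form. Orthogonality gives $d^{+}\xi=0$. Also $\delta\xi=0$, because $*\xi$ is a limit of exact forms. So $\xi$ is smooth. For a cut-off function $\zeta$,
$$\int\zeta^{2}|d\xi|^{2}=-\int\zeta^{2}\,d\xi\wedge d\xi=2\int\zeta\,d\zeta\wedge\xi\wedge d\xi\leq2\|\zeta\,d\xi\|_{L^{2}}\|d\zeta\|_{L^{\infty}}\|\xi\|_{L^{2}}.$$
Letting $\zeta\to1$ with $\|d\zeta\|_{L^{\infty}}\to0$ shows that $d\xi=0$. The forms $\alpha^{-}$, $d\alpha^{-}$ and $\xi$ are in $L^{2}$, so Stokes' theorem gives
$$\|\xi\|_{L^{2}}^{2}=\int\xi\wedge d\alpha^{+}=-\int\xi\wedge d\alpha^{-}=0.$$

There are thus $\eta_{j}\in C_{c}^{\infty}(\Lambda^{+})$ such that $\beta_{j}=\alpha^{+}+\eta_{j}$ satisfies $\|d\beta_{j}\|_{L^{2}}\to0$. We now apply the Weitzenb\"ock formula for self-dual two-forms, as in \cite{MW}. Its boundary term at radius $r$ is $O(r^{-2})$, so
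$$\int\big(|\nabla\beta_{j}|^{2}+2\ip{(\rho-A)\beta_{j}}{\beta_{j}}\big)=2\int|d\beta_{j}|^{2}\to0.$$
As $\rho-A\geq0$, we have $\nabla\beta_{j}\to0$ in $L^{2}$. In particular, $\nabla\eta_{j}$ is bounded in $L^{2}$. Hardy's inequality along rays then bounds $\int r^{-2}|\eta_{j}|^{2}$ over the end. So a subsequence of the $\eta_{j}$ converges weakly in $H^{1}_{\mathrm{loc}}(M)$ to some $\eta$. The form $\beta=\alpha^{+}+\eta$ is parallel, and $r^{-1}\eta$ is square-integrable on the end. Since $\nabla\eta=-\nabla\alpha^{+}=O(r^{-5})$, it follows that $\eta\to0$ at infinity.

Thus $\beta$ is a parallel self-dual form asymptotic to $\omega_{0}$. It has length $\sqrt2$, so it is the K\"ahler form of a complex structure $J$ asymptotic to $J_{0}$. As $\Phi^{*}J$ is dilation-invariant, $\Phi^{*}J=J_{0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\gamma_{0}$ be the standard metric on $S^{3}/\Gamma$. By Proposition \ref{flat}, every element of $\MM(\gamma_{0})$ is $J_{0}$-K\"ahler. Conversely, a $J_{0}$-K\"ahler expander over $\gamma_{0}$ has $R\geq0$ by Lemma \ref{scalar}, and so is $\WP$. By Theorem \ref{kahler}, $\MM(\gamma_{0})$ is empty if $M_{\Gamma}$ contains a $(-2)$-curve. Otherwise it consists of a single expander, which lives on $M_{\Gamma}$. By Proposition \ref{count}, the same holds for $\MM(\gamma)$ whenever $\Ric_{g_{\gamma}}\geq0$.

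Let $\theta$ be an orientation-preserving isometry of $(S^{3}/\Gamma,\gamma)$, extended radially to $C_{0}$. If $(M,g,f,\Phi)$ lies in $\MM(\gamma)$, then so does $(M,g,f,\Phi\circ\theta)$. By uniqueness, there is an isometry $\Psi$ of $(M,g)$ with $\Psi\circ\Phi=\Phi\circ\theta$.
\end{proof}

\section{Proofs of Theorem \ref{thmB} and Corollary \ref{corC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Section \ref{cones}, the cone has $\Ric\geq0$. So (ii) and (iii) are equivalent by Lemma \ref{gap}, and (i) implies (ii) by Lemma \ref{scalar}.

Assume (ii). The link has positive Ricci curvature, hence finite fundamental group. By the classification of two-dimensional K\"ahler cones \cite[Theorem 2.5]{CDS}, $(C_{0},J_{0})$ is biholomorphic to some $\C^{2}/\Gamma$, and its oriented link is then $S^{3}/\Gamma$. Since a $\WP$ expander exists, Theorem \ref{thmA} shows that $M_{\Gamma}$ has no $(-2)$-curves. Theorem \ref{kahler} now provides a $J_{0}$-K\"ahler expander with the same cone. It is $\WP$ because (i) implies (ii). By the uniqueness in Theorem \ref{thmA}, it is the given expander.
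\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The cone has $\Ric\geq0$. As in \cite{BCC}, the map $(z_{1},z_{2})\mapsto(z_{1},\bar z_{2})$ identifies the link of $\C^{2}/\Gamma_{p,p-q}$ with that of $\C^{2}/\Gamma_{p,q}$, reversing orientation. For admissible $(p,q)$, Theorem \ref{thmA} therefore gives a smooth expander. The $A_{n}$ singularity is the case $(p,q)=(n+1,1)$, which is admissible for $n\geq2$.

For $D_{n}$, put $m=n-2\geq2$. Up to conjugacy in $O(4)$, the binary dihedral group $G$ of order $4m$ is generated by $\Gamma_{2m,1}$ and $\theta(z_{1},z_{2})=(-\bar z_{2},\bar z_{1})$. The map $\theta$ induces a free, orientation-preserving, isometric involution of the flat cone $(\C^{2}\setminus\{0\})/\Gamma_{2m,1}$. By Theorem \ref{thmA}, this extends to an isometric involution of the K\"ahler expander on $\mathcal{O}(-2m)$. By continuity it acts on the zero section as the antipodal map, so it is free. The quotient is a smooth $\WP$ expander with flat cone $\R^{4}/G$. Proposition \ref{count} then gives a smooth expander for every cone over $S^{3}/G$ with $\Ric\geq0$.

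Finally, suppose that an AC expanding gradient soliton with cone $C_{0}$ is K\"ahler for some $J$. Then $\Phi^{*}J$ is a parallel complex structure on $C_{0}$. A non-flat K\"ahler cone of complex dimension two has no parallel orthogonal complex structures other than $\pm J_{0}$; this is shown in the proof of \cite[Claim 3.2]{BCC}. After replacing $J$ by $-J$ if necessary, the soliton is $J_{0}$-K\"ahler. By Theorem \ref{kahler}, the minimal resolution of $C_{0}$ then has no $(-2)$-curves. This is false for $D_{n}$. It is also false for $\C^{2}/\Gamma_{p,p-q}$: admissibility gives $p/q>2$, so $p/(p-q)<2$, and the continued fraction of $p/(p-q)$ begins with $2$.
\end{proof}

\end{document}
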